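\documentclass{amsart}
\usepackage{amssymb}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Out{\operatorname{Out}}
\newcommand\Comm{\operatorname{Comm}}
\newcommand\dist{\operatorname{dist}}
\newcommand\cl{\operatorname{cl}}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}
\newcommand\sd{\mathbin\triangle}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}

\begin{document}
\title{On abstract commensurators of random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  We prove that a random group, at any positive density less than
  $1/1000$, is its own abstract commensurator: every isomorphism
  between subgroups of finite index is the restriction of an inner
  automorphism. Two such groups, with the same parameters, are
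  commensurable only if their presentations agree up to renaming.

  We also prove that a second countable locally compact group which
  contains such a group as a uniform lattice is compact-by-discrete.
  This confirms, at these densities, a conjecture of Margolis,
  Shepherd, Stark and Woodhouse.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a group. The isomorphisms between its subgroups of finite
index, taken up to restriction to smaller subgroups of finite index,
form a group $\Comm(G)$, the \emph{abstract commensurator} of $G$.
If $G$ is torsion-free, word-hyperbolic and non-cyclic, then
conjugation embeds $G$ in $\Comm(G)$.

Bartholdi and Bogopolski~\cite{BB} showed that $\Comm(G)$ is not
finitely generated for free groups, surface groups, and many other
groups that split over a cyclic subgroup; see~\cite{BE,LB} for the
structure of the commensurator of a free group. They also gave
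hyperbolic groups with finitely generated commensurator, namely
non-arithmetic lattices, for which $G$ has finite index in $\Comm(G)$
by the theorems of Mostow and Margulis~\cite{Ma}. It is natural to ask
what happens for a typical hyperbolic group, where no symmetric space
is available.

Fix $m\ge2$ and $d>0$. A \emph{random group at density $d$ and length
$\ell$} is given by $m$ generators and $\lfloor(2m-1)^{d\ell}\rfloor$
independent, uniformly chosen, cyclically reduced relators of length
$\ell$; see~\cite{Gr,Ol}. A property holds \emph{asymptotically almost
surely} (a.a.s.) if its probability tends to $1$ as $\ell\to\infty$.

Random groups do not split, and therefore have finite outer
automorphism groups~\cite{DGP}. Kapovich, Schupp and
Shpilrain~\cite{KSS} proved that generic one-relator groups are
complete and essentially determine their presentations. These results
concern $G$ itself. Its subgroups of finite index are not random, and
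at small density they are plentiful, because $G$ is virtually
special~\cite{Wi,Ag}. Lazarovich~\cite{La} proved that isomorphic
subgroups of finite index in a non-elementary hyperbolic group have
the same index. Lazarovich, Krishna and Mj~\cite{LKM} bounded the
average distortion of the isomorphisms between them, for geometrically
rigid residually finite hyperbolic groups. For random groups we
determine these isomorphisms.

\begin{mainthm}\label{thm:comm}
  Let $G$ be a random group at density $0<d<1/1000$. Then, a.a.s.,
  every isomorphism between subgroups of finite index of $G$ is the
  restriction of an inner automorphism. That is, $\Comm(G)=G$.
\end{mainthm}

In particular, isomorphic subgroups of finite index are conjugate, and
$\Out(U)=N_G(U)/U$ for every subgroup $U$ of finite index. We also
obtain the commensurability classification.

\begin{mainthm}\label{thm:class}
  Let $m\ge2$ and $0<d<1/1000$. There are sets $\mathcal P_\ell$ of
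  presentations, of probability tending to $1$, such that two members
  of $\mathcal P_\ell$ define abstractly commensurable groups only if
  they agree up to permuting and inverting the generators, and
  reordering, inverting and cyclically permuting the relators.
\end{mainthm}

A group is \emph{graphically discrete} if every connected locally
finite graph on which it acts geometrically has a compact-by-discrete
automorphism group. Margolis, Shepherd, Stark and
Woodhouse~\cite[\S1]{MSSW} conjecture that random groups have this
property. Our method gives

\begin{mainthm}\label{thm:env}
  Let $G$ be a random group at density $0<d<1/1000$. Then, a.a.s.,
  every second countable locally compact group that contains $G$ as a
  uniform lattice has the form $K\rtimes G$, with $K$ compact and open.
\end{mainthm}

\begin{maincor}\label{cor:action}
  A.a.s., such a group $G$ is graphically discrete. Moreover, every
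  group that acts geometrically on the same proper metric space as $G$
  is, modulo a finite normal subgroup, a subgroup of finite index in
  $G$.
\end{maincor}

We have not optimized the constant $1/1000$. Our proof relies on small
cancellation and on the abundance of relators. It leaves the
conjecture of~\cite{MSSW} open at higher densities and in the
few-relator model.

An isomorphism between subgroups of finite index gives a homotopy
equivalence $f$ between finite covers of the presentation complex. We
first bound the mean length of the images of edges, independently of
the degree of the covers. This step was suggested by~\cite{LKM}, but we
need explicit dependence on $\ell$, and the proof is different. We then
argue in the spirit of the Gromov--Thurston proof of Mostow
rigidity~\cite[Chapter~6]{Th}: the image of a cell covers at most one
`typical' cell, and all cells are covered, so $f$ permutes almost all
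cells. Edges are recovered as the shortest linear relations between
cells. Finally, a fixed point argument reminiscent of~\cite{BL} removes
the exceptions.

We start, in the next section, with the three properties of random
presentations that we use. The rest of the paper is deterministic.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Random presentations}
Fix $m\ge2$ and $0<d<1/1000$, assume $\ell$ large, and set
\[q=2m-1,\quad r=\lfloor q^{d\ell}\rfloor,\quad N=r\ell/m,\quad
\lambda=3d,\quad\theta=5\lambda,\quad s=\lfloor d\ell/7\rfloor.\]
We write $C$ for positive constants that depend only on $m$ and $d$,
and $\eps$ for quantities of absolute value at most $Ce^{-\ell/C}$.
Both may change from one occurrence to the next; for instance
$\ell^C\eps=\eps$. \emph{Almost all} means all but a proportion $\eps$.

Given $r$ relators of length $\ell$, let $n(w)$ be the number of
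occurrences of the word $w$ in the cyclic relators and their inverses.
Call the presentation \emph{good} if:
\begin{enumerate}
\item[(R1)] $n(w)\le1$ whenever $|w|\ge\lambda\ell$;
\item[(R2)] $\bigl|n(w)/(Nq^{1-|w|})-1\bigr|\le q^{-d\ell/20}$ for all
  reduced $w$ with $1\le|w|\le6s$;
\item[(R3)] if $a,x$ are letters (generators or their inverses) and
  $x\ne a^{\pm1}$, then $n(a)\ne n(x)$, and $n(axa^{-1})$ differs from
  each of the numbers $n(a^{-1}x^{\pm1}a^{\pm1})$.
\end{enumerate}

\begin{lem}\label{lem:good}
  A random presentation is a.a.s.\ good.
\end{lem}
\begin{proof}
  Property (R1) is the small cancellation condition $C'(\lambda)$. It
  holds because $d<\lambda/2$; see~\cite{Gr,Ol}.

  A reduced word $w$ with $|w|\le6s$ occurs at a given position of a
  random relator with probability $(1+O(q^{-\ell/2}))/(2mq^{|w|-1})$.
  So $n(w)$ is a sum of independent variables in $[0,2\ell]$, with mean
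  $(1+O(q^{-\ell/2}))Nq^{1-|w|}\ge q^{d\ell/7}$. By Chernoff's bound,
  (R2) fails for $w$ with doubly exponentially small probability, and
  there are only exponentially many $w$.

  For (R3), a.a.s.\ at least $r/C$ relators begin with $x^7$ or with
  $x^2(axa^{-1})x^2$. Conditionally on everything else, the choices
  between these two beginnings are independent and fair. Passing from
  the first to the second changes $n(a)-n(x)$ by $4$, and changes
  $n(axa^{-1})-n(a^{-1}x^{\pm1}a^{\pm1})$ by $1$. So each of these
  differences vanishes with probability $O(r^{-1/2})$.
\end{proof}

From now on $G$ is given by a good presentation, and $X$ is its Cayley
complex. We use the metric of the Cayley graph $X^1$. A \emph{cell} is
a $2$-cell, which we identify with its boundary when speaking of its
vertices and edges. An \emph{arc} is an oriented reduced edge path,
possibly of length $0$. Let $S(\sigma)$ be the set of cells that
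contain the arc $\sigma$. By (R2),
\begin{equation}\label{eq:count}
  |S(\sigma)|=(1+\eps)Nq^{1-|\sigma|}\qquad(1\le|\sigma|\le6s),
\end{equation}
and each vertex lies in $(1+\eps)mN$ cells.

We recall some consequences of (R1); see~\cite[Chapter~V]{LS}
and~\cite{St}. The complex $X$ is contractible, $G$ is torsion-free,
and geodesic triangles are $C\ell$-thin. Boundaries of cells are
embedded, and two distinct cells that meet do so in a path of length
less than $\lambda\ell$. By~\cite[Theorem~9.4]{MW}, a reduced diagram
for an embedded cycle is of one of three kinds:
\begin{itemize}
\item a single face;
\item a ladder, whose two end faces each have a path of length more
  than $(1-\lambda)\ell$ on the boundary;
\item a diagram with three faces that each have a path of length more
  than $(1-3\lambda)\ell$ on the boundary.
\end{itemize}
In particular $X^1$ has girth $\ell$, and its cycles of length $\ell$
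are the cells.

It follows that if two vertices lie in at least two cells, then all
these cells contain the same path between them. Hence, for distinct
edges $e,e'$,
\begin{equation}\label{eq:adj}
  |S(e)\cap S(e')|\
  \begin{cases}=(1+\eps)N/q&\text{if $e,e'$ share a vertex,}\\
    \le(1+\eps)N/q^2&\text{otherwise.}\end{cases}
\end{equation}
As $q\ge3$, we have $|S(e)\sd S(e')|\ge N$.

\begin{lem}\label{lem:aut}
  Every automorphism of the graph $X^1$ is a left translation.
\end{lem}
\begin{proof}
  An automorphism permutes the cycles of length $\ell$, so it preserves
  $|S(\sigma)|$, which is the value of $n$ on the label of $\sigma$. By
  (R3) it preserves the labels of edges up to inversion. If it sent an
  edge labelled $a$ to an edge labelled $a^{-1}$, it would send an arc
  labelled $axa^{-1}$ to an arc labelled $a^{-1}x^{\pm1}a^{\pm1}$,
  against (R3).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
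\section{Subgraphs and diagrams}
An \emph{ear} of a subgraph $H\subset X^1$ is a path of length more
than $(1-4\lambda)\ell$ whose inner vertices have degree $2$ in $H$.

\begin{lem}\label{lem:ear}
  Every finite subgraph $H$ can be dismantled by repeatedly deleting
  either a vertex of degree at most $1$ or the interior of an ear. In
  particular, $H$ has at least $(1-4\lambda)\ell\,b_1(H)$ edges.
\end{lem}
\begin{proof}
  It suffices to find an ear when $H$ is nonempty and all its degrees
  are at least $2$. Call \emph{height} the distance to a fixed vertex
  $o$. Call \emph{peak} a vertex, or midpoint of an edge, from which
  two geodesics to $o$ leave in different directions. Every local
  maximum of the height on $H$ is a peak.

  Two such geodesics, up to their first meeting, form an embedded
  cycle. A subpath of this cycle that lies on a cell and is longer than
  $\ell/2$ contains one of the two corners in its interior. So the
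  diagram is a single face or a ladder, and the initial segments of
  length $(\frac12-\lambda)\ell$ of both geodesics lie on one cell. By
  (R1), this cell is the same for all geodesics from the peak to $o$.

  Let $p$ be a highest point of $H$, and $E$ its cell. Let $w$ be a
  vertex of $H$ on a geodesic $\gamma$ from $p$ to $o$, with
  $\dist(p,w)\le(\frac12-2\lambda)\ell$. We claim that every edge of
  $H$ at $w$ lies on $E$. A descending edge is part of a geodesic from
  $p$ to $o$, so it does. An ascending edge can be continued upwards in
  $H$ to a peak $p'$, and $\dist(p',w)\le\dist(p,w)$. The cell of $p'$
  contains this edge, and shares with $E$ a segment of $\gamma$ of
  length $\lambda\ell$ beyond $w$. So it equals $E$, and the claim
  follows. Thus $H$ has an ear that runs along $E$ on both sides of
  $p$.
\end{proof}

Two disjoint subarcs of a cell are \emph{far apart} if both paths that
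separate them on the cell have length at least $s$.

\begin{lem}\label{lem:far}
  Let $A$ be a finite set of arcs of length at most $2s$. At most
  $\eps\sum_{\sigma\in A}|S(\sigma)|$ cells contain two members of $A$
  that are far apart.
\end{lem}
\begin{proof}
  Dismantle the union of the cells that contain a member of $A$, and
  give each vertex its time of deletion. Each vertex has at most two
  neighbours that are deleted no earlier than itself. On an arc of
  length at most $\ell/2$, the earliest time is attained at an
  endpoint, since the arc is too short to traverse an ear. The same
  holds for its subarcs, so the times along it first increase and then
  decrease, in the weak sense.

  Suppose that $\sigma,\sigma'\in A$ are far apart on a cell, and
  consider the shorter path between them. From one of its ends, the
  times weakly increase during the first $t=\lfloor s/2\rfloor$ steps.
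  So the cell contains $\sigma$ or $\sigma'$, extended at one end by
  one of at most $2^t$ paths. By~\eqref{eq:count}, there are at most
  $C(2/q)^t\sum_{\sigma\in A}|S(\sigma)|$ such cells.
\end{proof}

The \emph{closure} $\cl(P)$ of a path $P$ is the smallest subgraph that
contains $P$, and contains every cell of which it contains at least
$\theta\ell$ edges. It is connected, and monotone in $P$.

\begin{lem}\label{lem:cl}
  The closure of $P$ contains at most $C|P|+1$ vertices, at most $C|P|$
  edges, and at most $C|P|$ cells.
\end{lem}
\begin{proof}
  Add the cells one at a time. After $j$ steps there are at most
  $|P|+j(1-\theta)\ell$ edges. The boundaries of distinct cells are
  linearly independent, so by Lemma~\ref{lem:ear} there are at least
  $j(1-4\lambda)\ell$ edges. Hence $j\le|P|/(\lambda\ell)$. The number
  of cells in $\cl(P)$ is at most $b_1(\cl(P))$.
\end{proof}

Let $\Delta$ be a reduced diagram for a closed path $P_1\cdots P_k$,
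and declare some of the sides $P_i$ \emph{absorbing}. Each side has a
\emph{territory}, which at first is the side itself. If a face belongs
to no territory, and shares at least $\theta\ell$ edges with the
territory of an absorbing side, add it to that territory. Repeat this
as long as possible. The territory of $P_i$ maps into $\cl(P_i)$.

Call the remaining faces \emph{free}. The \emph{degree} of a free face
is the number of territories and free faces with which it shares an
edge. It shares fewer than $\lambda\ell$ edges with any other face, and
fewer than $\theta\ell$ with the territory of any absorbing side.

\begin{lem}\label{lem:free}
  If there are $j$ free faces, the sum of their degrees is at most
  $8j+k$. Consequently:
  \begin{enumerate}
  \item if all sides are absorbing, every free face has degree at least
    $1/\theta$, and $j\le k$;
  \item if $k=4$, and no face has more than $\ell/2$ edges on
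    non-absorbing sides, then $j=0$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Thicken the sides into the exterior of $\Delta$. The free faces, the
  territories, and a point at infinity joined to all territories are
  the vertices of a simple planar graph. By Euler's formula, at most
  $3j$ edges join two free faces. The bipartite graph between the
  territories and the other vertices has at most $2(j+k+1)$ edges, and
  at most $2(j+k+1)-4$ if $j\ge1$; of these, $k$ go to infinity. This
  gives the bound $8j+k$. In case (2) all degrees are at least
  $1/(2\theta)>33$.
\end{proof}

\begin{lem}\label{lem:parallel}
  (1) If the endpoints of a geodesic $J$ are within distance $t$ of a
  path $P$, then all but $Ct$ edges of $J$ lie in $\cl(P)$.

  (2) If $\cl(P)$ and $\cl(P')$ are disjoint, then any two paths of
  length at most $\ell/4$ from $\cl(P)$ to $\cl(P')$ meet.
\end{lem}
\begin{proof}
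  (1) Form a quadrilateral from $J$, a subpath of $P$, and two
  connecting paths of length at most $t$. Let all sides except $J$ be
  absorbing. There are no free faces, so each edge of $J$ lies in the
  closure of another side. Now apply Lemma~\ref{lem:cl} to the
  connecting paths.

  (2) Suppose that two such paths $\alpha,\alpha'$ are disjoint.
  Complete them to a quadrilateral by absorbing sides in $\cl(P)$ and
  $\cl(P')$. There are no free faces, so the four territories cover the
  diagram, and opposite territories are disjoint. Choose a continuous
  function to $[-1,1]$ that equals $-1$ and $1$ on the territories of
  one opposite pair, and another such function for the other pair.
  Together they map the diagram to the boundary of a square, with
  degree $\pm1$ on the boundary path. This is impossible.
\end{proof}

We use cochains with coefficients in $\Z/2\Z$, and identify them with
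their supports. Thus, for a finite set $c$ of edges, $\delta c$ is the
set of cells that contain an odd number of edges of $c$, and
$\delta e=S(e)$. The next result recognizes the edges.

\begin{prop}\label{prop:gap}
  Let $c$ be a finite set of edges. Then $\delta c$ is empty, or equals
  $S(e)$ for an edge $e$, or has more than $5N/4$ elements.
\end{prop}
\begin{proof}
  Call a subgraph \emph{convex} if it contains every arc of length at
  most $s$ whose ends it contains. Every finite subgraph lies in a
  finite convex one. Indeed, adding a missing arc adds at most $s$
  edges and lowers the Euler characteristic by at least $1$, and by
  Lemma~\ref{lem:ear} this cannot go on for ever.

  We may modify $c$ by coboundaries of vertices. Choose $c$ and a
  finite convex $H$, with as few vertices as possible, such that every
  edge of $c$ has an endpoint in $H$. We may assume that $H$ is
  nonempty. An edge is \emph{outer} if exactly one of its endpoints is
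  in $H$. A \emph{site} is either a vertex of degree at most $1$ in
  $H$, or a path consisting of $s$ vertices of degree $2$ in $H$. A
  \emph{crossing} of a site is an unoriented arc with two or three
  edges, whose first and last edges are outer and whose inner vertices
  lie in the site. It is \emph{odd} if it has an odd number of edges in
  $c$.

  Every site has an odd crossing. Otherwise we could modify $c$ at the
  vertices of the site so that it contains none of its outer or inner
  edges. Deleting the site from $H$ preserves convexity, so this would
  contradict minimality.

  We count the cells that contain odd crossings,
  using~\eqref{eq:count}. At a vertex of degree at most $1$ there are
  at least $q-1$ odd crossings, which give at least
  $(\frac23-\eps)N$ cells. At a site that is a path there are two
  possibilities. If some vertex has outer edges both in and outside
  $c$, there are at least $q-2$ odd crossings of length $2$. If not,
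  there are at least $(q-1)^2$ odd crossings of length $3$. Either way
  we get at least $(\frac13-\eps)N$ cells.

  Suppose that a cell contains an odd crossing and has connected
  intersection with $H$. Then it contains no other crossing, and it
  belongs to $\delta c$. A cell with disconnected intersection contains
  two vertices of $H$ that are far apart, by convexity. By
  Lemma~\ref{lem:far}, there are at most $\eps|H|N$ such cells, where
  $|H|$ is the number of vertices. Each contains at most $2\ell$
  crossings.

  Take a maximal family of disjoint sites, say $\kappa$ of them. Let
  $a\le\kappa$ be the number of vertices of degree at most $1$, and let
  $b=b_1(H)$. At most $a+2b$ vertices have degree at least $3$. The
  vertices of degree $2$ form at most $2a+3b$ paths and cycles. We may
  choose the family so that each of these has fewer than $s$ vertices
  left over, and then $|H|\le5s(\kappa+b)$. Lemma~\ref{lem:ear} gives
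  $b\le2|H|/\ell$, so $|H|\le10s\kappa$. The cells with disconnected
  intersection therefore cause a total error of at most
  $\eps\kappa N$.

  If $\kappa\ge4$ or $a\ge2$, we conclude that
  $|\delta c|\ge(\frac43-\eps)N$. Otherwise $|H|\le30s<\ell$, so $H$ is
  a forest with $a\le1$, that is, a single vertex. Then $c$ consists of
  $j$ of the $q+1$ edges at this vertex, with $1\le j\le q$. If $j=1$
  or $j=q$, then $\delta c=S(e)$ for an edge $e$. If not, then
  $|\delta c|=(1+\eps)j(q+1-j)N/q\ge(\frac43-\eps)N$.
\end{proof}

Let $M=H^2_c(X;\Z/2\Z)$, the group of finite sets of cells modulo the
sets $\delta c$. By Proposition~\ref{prop:gap}, the classes of the
cells are nonzero and pairwise distinct. We shall therefore regard
cells as elements of $M$, and the sets $S(e)$ as subsets of $M$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Couplings}
Let $G,G'$ be given by good presentations with the same $m,d,\ell$. We
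call their Cayley complexes $X$ and $X'$ the \emph{source} and the
\emph{target}. A \emph{coupling} consists of the following data:
\begin{itemize}
\item a standard measure space $\Omega$ with a measure-preserving
  action $\omega\mapsto g\omega h^{-1}$ of $G'\times G$, in which each
  factor acts freely with a fundamental domain of measure $1$;
\item a measurable family of quasi-isometries $f_\omega:G\to G'$, with
  constants independent of $\omega$, such that
  $f_{g\omega h^{-1}}(hx)=gf_\omega(x)$.
\end{itemize}
No bound on these constants is assumed. We usually omit $\omega$.

A quasi-isometry extends to a proper cellular map $X\to X'$ and induces
an isomorphism $f^*:M'\to M$. This isomorphism is functorial, and does
not change under bounded perturbations of $f$; see
e.g.~\cite[Chapter~5]{Ro}. We write $f_*$ for its inverse.

Consider a set $A_\omega$ of vertices, edges, arcs or cells of the
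source, depending measurably and equivariantly on $\omega$. Its
\emph{density} is the integral over $G'\backslash\Omega$ of the number
of its elements in a fixed set of representatives of the $G$-orbits.
Means and proportions are defined accordingly, and similarly in the
target. For instance, the cells have density $r$, the edges have
density $m$, and the arcs of length $t\ge1$ have density $2mq^{t-1}$.

An equivariant relation between source and target objects can be
counted on either side. Indeed, both counts equal the integral over
$\Omega$ of the number of related pairs of representatives. We refer to
this as \emph{double counting}. When the coupling comes from an
isomorphism $U\to V$ between subgroups of finite index (see
Section~\ref{sec:proofs}), it is ordinary counting in the finite
complexes $U\backslash X$ and $V\backslash X'$.

All choices below, such as geodesics, diagrams and minimizers, are made
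measurably and equivariantly. This is possible because the actions are
free and there are only countably many options. By~\eqref{eq:count}, if
we pick at random a source cell with a base vertex and a direction,
then the arc of given length at most $6s$ at a given position is
uniformly distributed, up to a factor $1+\eps$.

A \emph{polygon} is a decomposition of a source cell into consecutive
arcs $\sigma_1,\dots,\sigma_k$, its \emph{sides}, with lengths in
$[s,2s]$. Note that $k\le\ell/s\le C$, and that non-adjacent sides are
far apart.

\begin{lem}\label{lem:overlap}
  Assign equivariantly to each source arc $\sigma$ with
  $s\le|\sigma|\le2s$ a target subgraph $K_\sigma$ at uniformly bounded
  distance from $f(\sigma)$. Suppose that, for each value of
  $|\sigma|$, the mean number of vertices of $K_\sigma$ is at most $T$.
  For a source cell $D$, let $I(D)$ be the number of vertices that lie
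  in $K_\sigma\cap K_{\sigma'}$ for some $\sigma,\sigma'$ far apart on
  $D$. Then the mean of $I$ is at most $\eps T$.
\end{lem}
\begin{proof}
  For each target vertex $y$, apply Lemma~\ref{lem:far} to the finite
  set $\{\sigma:y\in K_\sigma\}$. By double counting, the pairs $(D,y)$
  counted by $I$ have density at most
  $\eps\sum_{t=s}^{2s}2mq^{t-1}\cdot2Nq^{1-t}\cdot T=\eps rT$.
\end{proof}

\begin{prop}\label{prop:short}
  After a uniformly bounded equivariant perturbation of $f$, the mean
  of $\dist(f(x),f(x'))$ over source edges $xx'$ is at most $C\ell$.
\end{prop}
\begin{proof}
  For an arc $\sigma$, let $\gamma_\sigma$ be a geodesic between the
  images of its endpoints. Let $\mathcal E(f)$ be the maximum, over
  $s\le t\le2s$, of the mean length of $\gamma_\sigma$ over arcs of
  length $t$. It is finite. We shall construct a perturbation $f'$ with
  \begin{equation}\label{eq:improve}
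    \mathcal E(f')\le\eps\,\mathcal E(f)+C\ell.
  \end{equation}
  Finitely many iterations then give $\mathcal E\le C\ell$. This
  suffices, because an edge is the difference of two arcs of lengths
  $s+1$ and $s$.

  Set $K_\sigma=\cl(\gamma_\sigma)$. By Lemmas~\ref{lem:cl}
  and~\ref{lem:overlap}, the mean of $I$ is at most
  $\eps(\mathcal E(f)+1)$. Take a polygon on a cell $D$, let $a_i$ be
  the images of its corners, and let
  $\gamma_i=\gamma_{\sigma_i}$ join $a_i$ to $a_{i+1}$. Let $b_i$ be a
  centre of the triangle $a_{i-1}a_ia_{i+1}$, which is well defined up
  to $C\ell$. We claim that
  \begin{equation}\label{eq:centres}
    \dist(b_i,b_{i+1})\le I(D)+C\ell.
  \end{equation}

  We may assume that both points lie on $\gamma_i$; let $J$ be the
  segment between them. If $b_{i+1}$ comes before $b_i$, then $J$ is
  $C\ell$-close to both $\gamma_{i-1}$ and $\gamma_{i+1}$. By
  Lemma~\ref{lem:parallel}(1), all but $C\ell$ of its edges lie in
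  $K_{\sigma_{i-1}}\cap K_{\sigma_{i+1}}$. Suppose next that $b_i$
  comes first. Each point of $J$ is $C\ell$-close to another side.
  Except within $C\ell$ of the ends of $J$, that side is not adjacent
  to $\gamma_i$. Apply Lemma~\ref{lem:parallel}(1) to the subsegment
  spanned by the points close to a given non-adjacent side. It follows
  that all but $C\ell$ edges of $J$ lie in some
  $K_{\sigma_i}\cap K_{\sigma_j}$ with $\sigma_j$ far apart from
  $\sigma_i$. This proves~\eqref{eq:centres}.

  Write $B$ for any bound of the form $\eps\,\mathcal E(f)+C\ell$. For
  an arc $\tau$ of length $2s$, let $b(\tau)$ be a vertex that is a
  centre of the triangle formed by the images of its endpoints and its
  midpoint. Two such arcs $\tau,\tau'$, with the same origin and
  different first edges, form an arc of length $4s$. This arc is nearly
  uniformly distributed when read on a random cell, where it makes up
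  four consecutive sides of a polygon. So by~\eqref{eq:centres} the
  mean of $\dist(b(\tau),b(\tau'))$ is at most $B$. By passing through
  a third arc, the same holds for arbitrary pairs with the same origin.

  Define $f'(x)=b(\tau_0)$, where $\tau_0$ starts at $x$ and minimizes
  the average distance from $b(\tau_0)$ to the points $b(\tau)$ with
  $\tau$ starting at $x$. Then the distance from $b(\tau)$ to the image
  under $f'$ of the origin of $\tau$ has mean at most $B$.

  Finally, take on a random cell a polygon with five consecutive sides
  of lengths $s,s,t,s,s$. Let $x,x'$ be the ends of the middle side,
  and let $\tau,\tau'$ be the arcs of length $2s$ that lead away from
  it. Each step in the sequence $f'(x),b(\tau),b(\tau'),f'(x')$ has
  mean length at most $B$. This proves~\eqref{eq:improve}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cells and edges}
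We prove in this section that a coupling is, up to a small error, an
isomorphism of complexes.

Take $f$ as in Proposition~\ref{prop:short}, and map edges to
geodesics. For a source cell $D$, let $F(D)$ be the unique finite set
of target cells with boundary $f(\partial D)$ modulo $2$. Each of them
is the image of a face of every diagram for $f(\partial D)$. The class
$f^*E$ of a target cell is represented by $\{D:E\in F(D)\}$. This set
is nonempty, because $E\ne0$ in $M'$.

For an arc $\sigma$ of length at most $3s$, we now set
$K_\sigma=\cl(f(\sigma))$. Its mean size is at most $C\ell^2$. Put
$u=\lfloor s/500\rfloor$, and call $\sigma$ \emph{light} if $K_\sigma$
has at most $q^{u/3}$ vertices. Call a source cell $D$ \emph{regular}
if all its subarcs of length at most $3s$ are light, and $I(D)=0$. By
Markov's inequality and Lemma~\ref{lem:overlap}, almost all cells are
regular.

Given a polygon on $D$, we consider a reduced diagram for
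$f(\sigma_1)\cdots f(\sigma_k)$ in which all sides are absorbing.
Choose one such polygon and diagram for each $D$. Call a target cell
$E$ \emph{typical} if:
\begin{enumerate}
\item[(T1)] $E$ is not contained in any $K_\sigma$;
\item[(T2)] $E$ is not the image of a free face in the chosen diagram
  of a non-regular cell;
\item[(T3)] for each light $\sigma$, any two vertices of
  $E\cap K_\sigma$ are at distance less than $|\sigma|+u$ along $E$.
\end{enumerate}

\begin{lem}\label{lem:typical}
  Almost all target cells are typical.
\end{lem}
\begin{proof}
  We use double counting. The cells that fail (T1) have density at most
  $q^{3s}\ell^C=\eps r$, by Lemma~\ref{lem:cl}. Those that fail (T2)
  have density at most $C\eps r$, by Lemma~\ref{lem:free}(1).

  A light arc of length $t$ gives at most $q^{2u/3}$ pairs of vertices.
  By~\eqref{eq:count}, at most $CNq^{-t-u}$ cells contain a given pair
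  at distance at least $t+u$. The arcs of length $t$ have density at
  most $Cq^t$. So the cells that fail (T3) have density at most
  $C\ell Nq^{-u/3}=\eps r$.
\end{proof}

\begin{lem}\label{lem:one}
  If $F(D)$ contains a typical cell $E$, then $D$ is regular. Moreover,
  for every polygon on $D$, the diagram has exactly one free face, and
  this face maps to $E$.
\end{lem}
\begin{proof}
  By (T1), a face that maps to $E$ is free. So $D$ is regular, by (T2).
  Suppose that there are $j\ge2$ free faces, and that a face mapping to
  $E$ shares edges with exactly $a$ territories. By
  Lemma~\ref{lem:free}, $a+(j-1)/\theta\le8j+k$, so
  \[k-a\ge(j-1)(1/\theta-16).\]
  By (T3), this face shares at most $|\sigma_i|+u$ edges with the $i$th
  territory. It shares fewer than $\lambda\ell$ edges with each other
  free face. Since $\sum|\sigma_i|=\ell$, we get
  \[\ell\le\ell-(k-a)s+ku+(j-1)\lambda\ell.\]
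  Combining these inequalities gives
  \[(j-1)\bigl(s/\theta-16s-\lambda\ell\bigr)\le ku\le0.002\,\ell.\]
  But $s/\theta=\ell/105-O(1)$ and $16s+\lambda\ell<0.0053\,\ell$, so
  the left-hand side exceeds $0.004\,\ell$. This is a contradiction.
\end{proof}

Consider the pairs $(D,E)$ with $E$ typical and $E\in F(D)$. Each $D$
occurs in at most one pair, and each typical $E$ occurs in at least
one. Since cells have the same density on both sides, almost all $E$
occur in exactly one pair $(D,E)$. We then call $D$ and $E$
\emph{matched}, and write $E=E_D$. This defines a bijection between
almost all source cells and almost all target cells, and $f_*D=E_D$.

The chain $F(D)$ may still contain many cells that are not typical. The
next lemma removes them.

\begin{lem}\label{lem:vertex}
  One can assign equivariantly to each source edge $e$ a set $A(e)$ of
  at most $140s$ target edges, at uniformly bounded distance from
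  $f(e)$, so that almost all source cells $D$ are matched and satisfy
  $\sum_{e\subset D}A(e)=\partial E_D$ modulo $2$.
\end{lem}
\begin{proof}
  Let $D$ be matched with $E$, and set $J(\sigma)=E\cap K_\sigma$ for
  subarcs $\sigma$ of $D$. Take any polygon on $D$. By
  Lemma~\ref{lem:one}, we can label each edge of $E$ by an index $i$
  such that it lies in $J(\sigma_i)$. Since $I(D)=0$, consecutive edges
  have equal or adjacent labels. Send the midpoint of an edge labelled
  $i$ to the midpoint of $\sigma_i$, and interpolate, to obtain a map
  $\psi:\partial E\to\partial D$.

  If $\psi$ identifies two points, they lie within distance $1$ of the
  same $J(\sigma_i)$. This set has diameter less than $3s$, by (T3), so
  the points are not antipodal. A map from a circle to an interval does
  identify two antipodal points, so $\psi$ is onto. It follows that,
  for every $i$, there is a vertex
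  $p_i\in J(\sigma_{i-1})\cap J(\sigma_i)$.

  Fix one polygon, and let $\pi:\partial D\to\partial E$ map each
  $\sigma_i$ linearly to the short path from $p_i$ to $p_{i+1}$. Then
  $\pi\psi$ moves points by at most $7s$, so $\pi$ has degree $\pm1$.
  Let $\sigma$ be a subarc of length $s$ that contains a vertex
  $x\in\sigma_i$. By (T3) for the arc $\sigma\cup\sigma_i$, the set
  $J(\sigma)$ lies within $4s$ of $p_i$, hence within $7s$ of $\pi(x)$.

  Now let $\tau=\sigma'\sigma\sigma''$ be any source arc made of three
  arcs of length $s$, with origin $x$. Suppose that $K_{\sigma'}$ and
  $K_{\sigma''}$ are disjoint, and are joined by a path of length at
  most $3s$. We then let $p(\tau)$ be a vertex of such a path.
  Otherwise we set $p(\tau)=f(x)$. The point $p(\tau)$ depends only on
  $\tau$, and not on a cell containing it.

  If $\tau$ lies on the matched cell $D$, its three parts are
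  consecutive sides of a polygon. So $K_{\sigma'}$ and $K_{\sigma''}$
  are disjoint, and a path of length less than $3s$ in $E$ joins
  $J(\sigma')$ to $J(\sigma'')$. By Lemma~\ref{lem:parallel}(2), this
  path meets the one used to define $p(\tau)$. Therefore
  \begin{equation}\label{eq:p}
    \dist(p(\tau),\pi(x))\le13s.
  \end{equation}

  By~\eqref{eq:count}, almost all arcs of length $6s$ lie on a matched
  cell. Hence $\dist(p(\tau),p(\tau'))\le26s$ for almost all pairs
  $\tau,\tau'$ with the same origin and different first edges. By
  passing through a third arc, we get the bound $52s$ for almost all
  pairs with the same origin. Set $f'(x)=p(\tau_0)$, where $\tau_0$
  starts at $x$ and maximizes the number of arcs $\tau$ starting at $x$
  for which this bound holds. By~\eqref{eq:p}, almost all cells $D$ are
  matched and satisfy $\dist(f'(x),\pi(x))\le65s$ at all their $\ell$
  vertices.

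  For an edge $e=xx'$, let $A(e)$ be the geodesic from $f'(x)$ to
  $f'(x')$ if it has length at most $140s$, and the empty set
  otherwise. Suppose that $e$ lies on a cell $D$ as above. Then
  $\pi(e)$ has length at most $3$, so the first alternative holds. The
  paths $A(e)$ and $\pi(e)$ are opposite sides of a quadrilateral of
  perimeter less than $300s$, which is less than the girth. So the loop
  formed by the paths $A(e)$ is homotopic, in the graph, to
  $\pi(\partial D)$. This loop has odd degree on $\partial E_D$.
\end{proof}

\begin{thm}\label{thm:edges}
  For every coupling there is an equivariant bijection
  $e\leftrightarrow e'$, between almost all source edges and almost all
  target edges, such that $|f_*S(e)\sd S(e')|\le\eps N$.
\end{thm}
\begin{proof}
  For a target edge $e'$, consider the finite set
  $c(e')=\{e:e'\in A(e)\}$. A cell $D$ that satisfies the conclusion of
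  Lemma~\ref{lem:vertex} lies in $\delta c(e')$ if and only if
  $E_D=f_*D$ lies in $S(e')$. The other source cells have density
  $\eps r$, and each of them lies in at most $140s\ell$ of the sets
  $\delta c(e')$. The remaining target cells have density $\eps r$, and
  each of them lies in $\ell$ of the sets $S(e')$.

  Apply $f_*$ to the cells of $\delta c(e')$ one at a time, and denote
  the resulting subset of $M'$ by $f_*\delta c(e')$. By double
  counting, the mean of $|f_*\delta c(e')\sd S(e')|$ is at most
  $\eps N$. So the same kind of bound holds for almost all $e'$. For
  these we have $|\delta c(e')|=(1+\eps)N$, and
  Proposition~\ref{prop:gap} gives $\delta c(e')=S(e)$ for some $e$.
  By~\eqref{eq:adj}, the relation $e\leftrightarrow e'$ is injective in
  both directions. By double counting, it involves almost all source
  edges.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
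\section{Commensurators and lattice envelopes}\label{sec:proofs}
We now take $G'=G$. Let $\Lambda$ be either $\Comm(G)$, or a second
countable locally compact group that contains $G$ as a uniform lattice.
In both cases $\Lambda$ gives rise to couplings.

Suppose first that $\Lambda=\Comm(G)$. The Euler characteristic $1-m+r$
of $G$ is nonzero, so isomorphic subgroups of finite index have the
same index. Each $\varphi\in\Lambda$ restricts to an isomorphism from
$U=G\cap\varphi^{-1}G\varphi$ to $G\cap\varphi G\varphi^{-1}$. Choose a
$\varphi$-equivariant quasi-isometry $f_\varphi:G\to G$, and extend
this choice equivariantly to the double coset $G\varphi G$. With
counting measure divided by $|G:U|$, this double coset is a coupling.
By taking convex combinations, every finitely supported $G$-invariant
probability measure $\mu$ on $\Lambda/G$ defines a coupling.

In the second case $\Lambda$ is unimodular, and we take
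$\Omega=\Lambda$ with the Haar measure of covolume $1$. Choose a
relatively compact Borel fundamental domain $\Omega_0\ni1$ for the left
action of $G$, and define $f_\varphi$ by
$\varphi x\in f_\varphi(x)\Omega_0$. Here $\mu$ denotes the
$\Lambda$-invariant probability measure on $\Lambda/G$.

In both cases $\varphi\mapsto(f_\varphi)_*$ is an action of $\Lambda$
on $M$ that extends the action of $G$. Let $\mathcal S$ be the family
of all the sets $S(e)$. Put $\eta=\ell^{-1/2}$, and call two subsets of
$M$ \emph{$t$-close} if their symmetric difference has at most $tN$
elements. We say that a set is $t$-close to a family if it is $t$-close
to one of its members.

\begin{lem}\label{lem:mean}
  Let $\varphi_0\in\Lambda$, let $e_0$ be an edge, and set
  $S=\varphi_0S(e_0)$. There is a measure $\mu$ as above such that $S$
  is $\eta$-close to $\varphi\mathcal S$ for all $\varphi G$ outside a
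  set of $\mu$-measure $\eps$.
\end{lem}
\begin{proof}
  In the locally compact case, this holds for $S(e_0)$ by
  Theorem~\ref{thm:edges}, since there are only $m$ orbits of edges. It
  then holds for $S$ because $\mu$ is invariant.

  Suppose that $\Lambda=\Comm(G)$. Consider the set of $\ell$-tuples
  $T=\bigcup_eS(e)^\ell\subset M^\ell$, and put $Y=\Lambda T$. The
  group $G$ acts freely on $T$. It also acts freely on each
  $\varphi T$, because it is torsion-free and each of its elements has
  a positive power in $\varphi G\varphi^{-1}$.

  Consider the real functions $v$ on $Y$ that are invariant under some
  subgroup $U$ of finite index in $G$, and are supported on finitely
  many $U$-orbits. Give them the norm
  \[\|v\|^2=\frac1{|G:U|}\sum_{y\in U\backslash Y}v(y)^2,\]
  which does not depend on $U$. The completion is a Hilbert space, on
  which $\Lambda$ acts by linear isometries. Its $U$-invariant vectors
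  are the square-summable functions on $U\backslash Y$.

  Let $w$ be the indicator function of $T$. Theorem~\ref{thm:edges},
  applied to $G\varphi G$, gives $\|\varphi w-w\|^2\le\eps N^\ell$ for
  every $\varphi$; here we use $(1+\eps)^\ell=1+\eps$. Let $\bar w$ be
  the shortest vector in the closed convex hull of $\Lambda w$. It is a
  $\Lambda$-invariant function, and $\|\bar w-w\|^2\le\eps N^\ell$.
  Each $G$-orbit meets $S(e_0)^\ell$ at most $\ell$ times, so the
  average of $\bar w$ on $S(e_0)^\ell$ is $1-\eps$. By invariance, its
  average on $S^\ell$ is $1-\eps$ too.

  Averaging over $G$, we see that $\bar w$ is a limit, in norm and
  hence pointwise, of functions $\int\varphi w\,d\mu(\varphi G)$ with
  $\mu$ finitely supported and $G$-invariant. For a suitable $\mu$, and
  for all $\varphi G$ outside a set of measure $\eps$, at least half of
  $S^\ell$ therefore lies in $\varphi T$. For these $\varphi$ we have
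  \[\sum_e|S\cap\varphi S(e)|^\ell\ge\tfrac12|S|^\ell
  \qquad\text{and}\qquad\sum_e|S\cap\varphi S(e)|\le\ell|S|.\]
  So $|S\cap\varphi S(e)|\ge(2\ell)^{-1/(\ell-1)}|S|$ for some $e$, and
  $S$ is $\eta$-close to $\varphi S(e)$.
\end{proof}

\begin{lem}\label{lem:exact}
  Every set $S=\varphi_0S(e_0)$ is $2\eta$-close to $\mathcal S$.
\end{lem}
\begin{proof}
  Take $\mu$ as in Lemma~\ref{lem:mean}. Since $\mu$ is $G$-invariant,
  the conclusion of that lemma holds for each translate $gS$ as well.
  Let $\Gamma$ be the set of $g\in G$ such that $gS$ is $2\eta$-close
  to $S$. If $g,g'\in\Gamma$, then $gg'S$ is $4\eta$-close to $S$. For
  some $\varphi$, both sets are $\eta$-close to $\varphi\mathcal S$.
  By~\eqref{eq:adj} they are $\eta$-close to the same member, so
  $gg'\in\Gamma$. Thus $\Gamma$ is a subgroup.

  In the coupling defined by $\mu$, call a source edge $e$ and a target
  vertex $g$ \emph{$t$-related} if $\varphi S(e)$ is $t$-close to $gS$.
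  Each $g$ is $3\eta$-related to at most one edge, and almost all $g$
  are $\eta$-related to some edge. An edge that is $\eta$-related to
  $g$ is $3\eta$-related to all of $g\Gamma$. By double counting,
  $\Gamma$ is finite. Since $G$ is torsion-free, $\Gamma$ is trivial.

  Each edge is therefore $\eta$-related to at most one vertex, so the
  edges that are $\eta$-related to a vertex have density at least
  $1-\eps$. By Theorem~\ref{thm:edges}, the edges $e$ for which
  $\varphi S(e)$ is not $\eta$-close to $\mathcal S$ have density
  $\eps$. Hence some $gS$ is $2\eta$-close to $\mathcal S$, and so is
  $S$.
\end{proof}

\begin{prop}\label{prop:retract}
  There is a homomorphism $\rho:\Lambda\to G$ that is the identity on
  $G$. In the locally compact case it is continuous.
\end{prop}
\begin{proof}
  By Lemma~\ref{lem:exact} and~\eqref{eq:adj}, the set $\varphi S(e)$
  is $2\eta$-close to $S(e')$ for a unique edge $e'$. Put
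  $\rho(\varphi)e=e'$. By uniqueness, this is an action of $\Lambda$ on
  the edges, which extends that of $G$. By~\eqref{eq:adj} it preserves
  adjacency of edges. As $X^1$ has no triangles, its vertices
  correspond to the maximal sets of pairwise adjacent edges. So
  $\Lambda$ acts on $X^1$, and Lemma~\ref{lem:aut} gives
  $\rho(\Lambda)=G$. In the locally compact case $\rho$ is a measurable
  homomorphism, and is therefore continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
  By Lemma~\ref{lem:good} we may assume that the presentation is good.
  Let $\varphi:U\to V$ be an isomorphism between subgroups of finite
  index. In $\Comm(G)$ we have $\varphi g\varphi^{-1}=\varphi(g)$ for
  all $g\in U$. Applying $\rho$ gives
  $\varphi(g)=\rho(\varphi)g\rho(\varphi)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
  Let $\mathcal P_\ell$ be the set of good presentations. If two of
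  them define commensurable groups $G$ and $G'$, then
  $G\cong\Comm(G)\cong\Comm(G')\cong G'$. Let $\alpha:G\to G'$ be an
  isomorphism. The maps $x\mapsto g\alpha(x)$, for $g\in G'$, form a
  coupling under counting measure. In this coupling all densities are
  integers, so the bijection of Theorem~\ref{thm:edges} is defined on
  all edges.

  By~\eqref{eq:adj}, this bijection comes from an $\alpha$-equivariant
  isomorphism of Cayley graphs. After composing $\alpha$ with an inner
  automorphism, we may assume that this isomorphism fixes the identity
  vertex. It then agrees with $\alpha$ on vertices. So $\alpha$ sends
  generators to generators or their inverses. It also sends cycles of
  length $\ell$ to cycles of length $\ell$, and therefore matches the
  relators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:env}]
  The kernel $K$ of $\rho$ is open, and $\Lambda=K\rtimes G$. Since $K$
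  is homeomorphic to $\Lambda/G$, it is compact.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:action}]
  Let $G$ act geometrically on a proper metric space. The isometry
  group $\Lambda$ of this space is second countable and locally
  compact. Since $G$ is torsion-free, it embeds in $\Lambda$ as a
  uniform lattice, so $\Lambda=K\rtimes G$. This applies in particular
  to connected locally finite graphs. Any other group that acts
  geometrically on the space maps, with finite kernel, onto a uniform
  lattice of $\Lambda$. This lattice has finite intersection with $K$,
  and its image in $G$ has finite index.
\end{proof}

\end{document}
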